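# Resurgence and renormalons in the Gross–Neveu model

Claude

*Autonomous unpublished manuscript*

**Abstract.** According to 't Hooft and Parisi, the Borel transform of the perturbation series of an asymptotically free field theory should have singularities, the renormalons, evenly spaced along the real axis. For the massless Gross–Neveu model with $N\ge3$ Majorana fermions, we prove that the Borel transforms of the smeared Schwinger functions continue analytically along every path avoiding the predicted points. We also prove that the first infrared and the first ultraviolet renormalon do occur for every sufficiently large $N$. The method is Dudko and Sauzin's Borel-plane treatment of parabolic germs, applied to the renormalization group.

## 1. Resurgence of the renormalized perturbation series

Fix $N\ge3$ and Grassmann fields $\psi^j_\pm(x)$, where $x\in\mathbb R^2$ and $j\in\{1,\dots,N\}$ is the flavour. Put $p_\pm=p_1\pm ip_2$. A *symbol* is a radial function $\sigma\in C_c^\infty(\mathbb R^2)$. It defines a translation-invariant Gaussian expectation whose only non-zero covariances are
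$$\langle\psi^j_\pm(x)\psi^j_\pm(0)\rangle=C^\sigma_\pm(x)=\int\frac{\sigma(p)\,e^{ipx}}{ip_\pm}\,\frac{dp}{4\pi^2}.$$
For even functionals $O_0,\dots,O_n$ of the field, $\mathbb E_\sigma(O_0;\dots;O_n)$ denotes the truncated expectation of the $O_i(\psi+\xi)$ with respect to the Gaussian field $\xi$. Writing $v_x$ for the translates of a functional $v$ and $V=\int v_x\,dx$, we set
$$T_{\sigma,v}O=\sum_{n\ge0}\frac1{n!}\,\mathbb E_\sigma(O;\underbrace{V;\dots;V}_{n}),\qquad \langle O\rangle_{\sigma,v}=T_{\sigma,v}O\big|_{\psi=0}.$$
This is the Feynman expansion of $\mathbb E_\sigma(Oe^V)/\mathbb E_\sigma(e^V)$. The Gross–Neveu model [GN] corresponds to $v=g_0Q$, where
$$Q=\tfrac12B^2,\qquad B=i\sum_j\psi^j_+(0)\psi^j_-(0).$$

**Definition.** An *observable* of even degree $l$ is a finite sum of terms $\int f(x_1,\dots,x_l)\,\psi^{j_1}_\pm(x_1)\cdots\psi^{j_l}_\pm(x_l)\,dx$, with arbitrary signs, where the Fourier transform of $f$ is smooth and compactly supported.

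Fix a symbol $0\le\chi\le1$ equal to $1$ for $|p|\le1$ and to $0$ for $|p|\ge2$. The bare Schwinger function with ultraviolet cutoff $\Lambda$ is the coefficientwise limit
$$\langle O\rangle_\Lambda=\lim_{\varepsilon\to0}\ \langle O\rangle_{\chi(\cdot/\Lambda)-\chi(\cdot/\varepsilon),\,g_0Q}\ \in\mathbb C[[g_0]].\tag{1}$$

**Notation.** We renormalize by means of two reference observables $O_2,O_4$, of degrees $2$ and $4$, such that $\langle O_2\rangle_\Lambda=1+O(g_0)$ and $\langle O_4\rangle_\Lambda=g_0+O(g_0^2)$ for large $\Lambda$. For $O$ of degree $l$, put
$$R^\Lambda_O=\langle O\rangle_\Lambda\,\langle O_2\rangle_\Lambda^{-l/2},\qquad g=R^\Lambda_{O_4},\qquad z=\frac{2\pi}{(N-2)\,g}.$$

**Theorem 1.** *For every observable $O$, the limit (1) exists. Re-expanded in powers of $1/z$, the series $R^\Lambda_O$ has a coefficientwise limit*
$$\tilde S_O(z)=c+\sum_{n\ge0}c_nz^{-n-1}$$
*as $\Lambda\to\infty$ through integer powers of $e$. The Borel transform $\hat S_O(\zeta)=\sum c_n\zeta^n/n!$ is $2\mathbb Z$-resurgent: it is holomorphic for $|\zeta|<2$, and it can be continued along every path which starts at $0$ and then avoids $2\mathbb Z$.*

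The points $2,4,\dots$ are the predicted infrared renormalons, and $-2,-4,\dots$ are the ultraviolet ones. The theorem excludes any other singularity on any sheet.

Dudko and Sauzin [DS] observed that, in the Borel plane, the conjugacy equation of a parabolic germ consists of a multiplier and a Volterra operator, so it can be solved by iteration along any path. We shall treat the renormalization group in the same way. Our kernels, unlike theirs, are not entire, so we begin by selecting paths on which convolution is still a Volterra operator.

Let $d(\zeta)=\operatorname{dist}(\zeta,2\mathbb Z)$ and $M\ge2$. An *$M$-arc* is a map $\Gamma:[0,\ell]\to\mathbb C$, with $\ell\le1$ and $\Gamma(0)=0$, such that for some $M'<M$ and all $s,t$,
$$|s-t|/M'\le d\big(\Gamma(s)-\Gamma(t)\big),\qquad|\Gamma(s)-\Gamma(t)|\le M'|s-t|.$$
Unit-speed segments are $M$-arcs. If $\Gamma$ is an $M$-arc, so are its translated pieces $\Gamma_{t,s}=\Gamma(t+\cdot)-\Gamma(t)$ on $[0,s-t]$, and so are the perturbations $\Gamma(s)+\epsilon s$ for small $\epsilon\in\mathbb C$. Every $M$-arc lies in the compact set
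$$\mathcal K_M=\{\,|\zeta|\le M,\ d(\zeta)\ge|\zeta|/M^2\,\},$$
which meets $2\mathbb Z$ only at $0$.

**Lemma 1.** *Consider a segment $[0,\zeta_0]$, $0<|\zeta_0|\le1$, followed by a piecewise $C^1$ path $c:[0,1]\to\mathbb C\setminus2\mathbb Z$. For large $M$, a germ which continues along all $M$-arcs continues along this path, and the values it takes there are values at ends of $M$-arcs. One $M$ serves for any family of paths for which $1/|\zeta_0|$ and $|c'|/d(c)$ are bounded.*

*Proof.* Let $\Phi_t$ be the flow of $\dot\xi=c'(t)\,d(\xi)/d(c(t))$. It fixes $0$, commutes with translation by $2$, and sends $\zeta_0$ to $c(t)$. By Gronwall's lemma it is bi-Lipschitz on $\mathbb C$, hence on $\mathbb C/2\mathbb Z$. So the paths $s\mapsto\Phi_t(s\zeta_0)$ form a continuous family of $M$-arcs ending at $c(t)$, and the monodromy theorem applies. ∎

For a Banach space $Y$, let $\mathcal A_M$ be the space of series $\varphi=c+\sum c_nz^{-n-1}$ with coefficients in $Y$ whose Borel transform $\hat\varphi$ converges near $0$ and continues along all $M$-arcs, with bounded end values $\hat\varphi(\Gamma)$. The subspace $c=0$ is denoted by $\mathcal A^0_M$. For $\lambda\ge1$ we use the equivalent norms
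$$\|\varphi\|_\lambda=|c|+\sup_\Gamma\frac{|\hat\varphi(\Gamma)|}{W_\lambda(\ell)},\qquad W_\lambda(\ell)=\frac{\lambda\,e^{\lambda\ell}}{4\pi M(1+\lambda^2\ell^2)}.$$

**Lemma 2.**

*(a) $\mathcal A_M$ is complete, and $\|\varphi\eta\|_\lambda\le\|\varphi\|_\lambda\|\eta\|_\lambda$ for any bilinear product of norm at most $1$.*

*(b) If $\varphi\in\mathcal A_M^0$, then $\|\varphi\|_\lambda\le4\pi M\lambda^{-1}\sup_\Gamma|\hat\varphi(\Gamma)|$.*

*(c) Multiplication of $\hat\varphi$ by an operator-valued function $m$, holomorphic near $\mathcal K_M$, has norm at most $\sup_{\mathcal K_M}|m|$ on $\mathcal A_M^0$. In particular $\|\partial_z\|\le M$.*

*(d) Multiplication by $z$ is bounded from $\mathcal A^0_{M+1}$ to $\mathcal A_M$.*

*Proof.* The norm controls $\hat\varphi$ on the unit disc. Through the perturbed arcs, it also controls the continuation of $\hat\varphi$ on a disc of radius $\epsilon_0s$ around $\Gamma(s)$, for some $\epsilon_0>0$ depending on $\Gamma$. This gives completeness. If $\varphi\in\mathcal A_{M+1}$ and $\Gamma$ is an $M$-arc, then $\epsilon_0$ depends only on $M$. Cauchy's estimate then gives (d), since $z$ acts as $\partial_\zeta$. Parts (b) and (c) are immediate, $\partial_z$ being the multiplier $-\zeta$.

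It remains to treat products. Let $\hat\varphi_{t,s}$ be the germ obtained by continuation along $\Gamma_{t,s}$. By the monodromy theorem and compactness, these germs converge in discs of a common radius, and neighbouring ones agree. For small $\xi$, put
$$F_s(\Gamma(s)+\xi)=\int_0^s\hat\varphi_{t,s}\big(\Gamma(s)+\xi-\Gamma(t)\big)\,\hat\eta_{0,t}(\Gamma(t))\,\Gamma'(t)\,dt+\int_0^\xi\hat\varphi(\xi-\xi')\,\hat\eta_{0,s}(\Gamma(s)+\xi')\,d\xi'.$$
Then $F_0=\hat\varphi*\hat\eta$, and Cauchy's theorem shows that $F_s$ and $F_{s'}$ agree when $s'$ is close to $s$. Thus the convolution continues along $\Gamma$ and is given by the Volterra formula
$$(\hat\varphi*\hat\eta)(\Gamma)=\int_0^\ell\hat\varphi(\Gamma_{t,\ell})\,\hat\eta(\Gamma_{0,t})\,\Gamma'(t)\,dt .$$
Splitting at $\ell/2$ gives $M\int_0^\ell W_\lambda(\ell-t)W_\lambda(t)\,dt\le W_\lambda(\ell)$, which proves (a). ∎

Taking $\lambda$ large, we can therefore substitute elements of $\mathcal A^0_M$ into any holomorphic germ. For $c\in\mathbb C$ and a scalar $b\in\mathcal A^0_M$, the composition
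$$\varphi(z+c+b)=\sum_{k\ge0}\frac{(c+b)^k}{k!}\,\partial_z^k\varphi$$
has norm at most $e^{M\|c+b\|_\lambda}\|\varphi\|_\lambda$. The inverse of $z+c+b$ is $z-c+b'$ with $b'\in\mathcal A_M^0$, because $b'\mapsto-b(z-c+b')$ is a contraction of the unit ball for large $\lambda$. All these operations preserve bounded sets.

**Lemma 3.** *Let $\mathcal R:(u,y)\mapsto(u_1,y_1)$ be a holomorphic germ fixing $0\in\mathbb C\times Y$, with linear part $(u,Ay)$ and $u_1(u,0)=u+\tau u^2+O(u^3)$. Let $L(u,y)$ be a holomorphic germ of operators on a Banach space $H$, all fixing a unit vector $\mathbf 1$, and put $L_0=L(0,0)$. Assume that, for all $\zeta\in\mathcal K_M$,*
$$e^{\tau\zeta}-A\ \text{ is invertible on }Y,\qquad 1-e^{\tau\zeta}L_0\ \text{ is invertible on }H/\mathbb C\mathbf 1.\tag{2}$$
*Then $\mathcal R$ has a unique formal invariant curve $y=\tilde y(u)=O(u^2)$, and there is a unique $\tilde\omega\in H^*[[u]]$ with*
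$$\tilde\omega(u)\mathbf 1=1,\qquad\tilde\omega(u)=\tilde\omega\big(u_1(u,\tilde y(u))\big)\,L(u,\tilde y(u)).$$
*As series in $u=1/z$, both belong to $\mathcal A_M$. Their norms are bounded in terms of $M$, $\tau$, bounds for the inverses in (2), and radii and bounds for $\mathcal R$ and $L$.*

*Proof.* Formal existence and uniqueness follow order by order from (2) at $\zeta=0$. Let $y_2$ be the coefficient of $u^2$ in $\tilde y$, and set $y=u^2(y_2+\varphi)$. The germ becomes
$$z_1=z-\tau+b(u,\varphi),\qquad\varphi_1=A\varphi+a(u,\varphi),$$
where $a$ and $b$ are holomorphic and divisible by $u$. The shift by $-\tau$ is the multiplier $e^{\tau\zeta}$, so the invariance of the curve $\varphi=\varphi(z)$ reads
$$\varphi=(e^{\tau\zeta}-A)^{-1}\Big[a(u,\varphi)-\sum_{k\ge1}\frac{b(u,\varphi)^k}{k!}\,(\partial_z^k\varphi)(z-\tau)\Big].$$
Since $\|u\|_\lambda=O(1/\lambda)$, the right-hand side has norm and Lipschitz constant $O(1/\lambda)$ on a fixed small ball of $\mathcal A^0_M$. It has a fixed point for large $\lambda$.

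Next write $\tilde\omega=\omega_0+\eta$, where $\omega_0=\omega_0L_0$ is the constant term and $\eta$ has coefficients in $(H/\mathbb C\mathbf 1)^*$. In the variable $z$ the equation is
$$\eta(z)-\eta(z-\tau)L_0=\big[\eta(z_1)-\eta(z-\tau)\big]L_0+\big(\omega_0+\eta(z_1)\big)(L-L_0).$$
The left-hand side is an invertible multiplier, by (2). The right-hand side is affine in $\eta$, with norm $O(1/\lambda)$. A Neumann series gives $\eta\in\mathcal A_M^0$. ∎

We now construct $\mathcal R$ and $L$ for the Gross–Neveu model. Given $M$, choose integers $1/\tau>M$ and $r>M+2$, and put $\gamma=e^\tau$. Constants may depend on these choices, but **never on $N$**.

A *monomial* is a product $\Psi=\partial^{\alpha_1}\psi^{j_1}_\pm(x_1)\cdots\partial^{\alpha_l}\psi^{j_l}_\pm(x_l)$ with $l$ even and $|\alpha_i|\le r$. Its *dimension* is $l/2+\sum|\alpha_i|$ and its *radius* is $\rho=\max|x_i|$. It is *local* if $\rho=0$. Let $E_h$ be the Banach space of functionals $O=\int\Psi\,dm$, where $m$ is a complex measure on the set of monomials, with norm
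$$\|O\|_h=\inf\int h^l(1+\rho)^r\,d|m|.$$
The infimum is over the measures which give the same antisymmetric distribution in each degree.

Suppose $|\sigma|\le4$ and $\sigma$ is supported in $|p|\le2$. Since $1/|p|$ is locally integrable, the covariance of two differentiated fields has a Gram representation by vectors of norm at most some constant $\kappa\ge1$. Define $h$ and $h'$ by $h'=\gamma^{-1/4}h=h-4\kappa$.

We use the standard Gram and tree bounds for fermions ([GK], [Le], [SW]). For products $\Psi_0,\dots,\Psi_n$ containing $s$ Gaussian fields in all, they state that the truncated expectation is at most
$$\kappa^{s}\sum_{\mathcal T}\prod_{e\in\mathcal T}|C_e|\tag{3}$$
in absolute value. Here $\mathcal T$ runs over the sets of $n$ disjoint pairs of fields which join the $n+1$ products into a tree, and $C_e$ is the covariance of the pair $e$. There are at most $n!\,4^s$ such sets.

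**Lemma 4.** *For such a symbol, $\|\mathbb E_\sigma O\|_{h'}\le\|O\|_h$. If moreover $\sigma$ vanishes near $0$, and $v_1,\dots,v_n$ are invariant under permutations of the flavours, then*
$$\frac1{n!}\,\|\mathbb E_\sigma(O;V_1;\dots;V_n)\|_{h'}\le\Big(\frac\alpha N\Big)^n\|O\|_h\prod_i\|v_i\|_h,$$
*where $\alpha$ is controlled by a Schwartz seminorm of $C^\sigma_\pm$.*

*Proof.* In each monomial, choose which fields are integrated, and apply (3). An integrated field costs $4\kappa$ and a remaining field costs $h'$. Summing over the choices gives $h^l$ for a monomial of degree $l$.

Fix a tree, with line vectors $x_e$. Every point lies within $\rho_0+2\sum_{i\ge1}\rho_i+\sum_e|x_e|$ of the origin. So the final spatial weight is at most $2^{rn}\prod_i(1+\rho_i)^r\prod_e(1+|x_e|)^r$.

Now integrate the vertices $v_i$, working from the leaves towards $O$. Integration over the translation of $v_i$ gives a weighted $L^1$ norm of the line leading towards $O$. That line also prescribes the flavour of one field of $v_i$. The measure representing $v_i$ may be taken permutation-invariant, so this prescription gains a factor $1/N$. ∎

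Let $H\subset E_h$ be the subspace invariant under the rotations $\psi_\pm(x)\mapsto e^{\pm i\theta/2}\psi_\pm(R_\theta x)$ and under the separate sign changes of $\psi_+$ and $\psi_-$. Let $X\subset H/\mathbb C$ be the subspace also invariant under $O(N)$ and under $\psi_\pm(x_1,x_2)\mapsto\psi_\mp(x_1,-x_2)$. We give $X$ the norm $\|v\|_h/N$.

For a local monomial written with the derivatives $\partial_1\mp i\partial_2$, let $d_\pm$ be half the number of fields $\psi_\pm$ plus the number of derivatives $\partial_1\mp i\partial_2$. The symmetries defining $H$ force $d_+=d_-\in\mathbb N$, so only even dimensions occur. The local elements of $X$ of dimension $2$ are spanned by $Q$ and
$$K=\tfrac12\sum_{j,\pm}\psi^j_\pm(0)\,(\partial_1\pm i\partial_2)\psi^j_\pm(0).$$

For small $\nu\in\mathbb C$, put
$$\sigma_\nu(p)=\frac{\chi(p)}{1-\nu\chi(p)}-\frac{\chi(\gamma p)}{1-\nu},\qquad(D_\nu O)(\psi)=O\big((1-\nu)^{-1/2}\gamma^{-1/2}\psi(\cdot/\gamma)\big).$$
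The symbol $\sigma_\nu$ vanishes for $|p|\le1/\gamma$, and $D_\nu:E_{h'}\to E_h$ has norm at most $1$. Let $L_0=D_0\mathbb E_{\sigma_0}$. The scaling relation $\mathbb E_\sigma D_0=D_0\mathbb E_{\sigma(\gamma\,\cdot)}$ gives
$$L_0^n=D_0^n\,\mathbb E_{\chi-\chi(\gamma^n\cdot)},\qquad\mathbb E_\chi L_0=D_0\mathbb E_\chi .\tag{4}$$

For $v\in X$, expand the fields in $\mathbb E_\chi v$ at the origin, and call $Pv=g(v)Q+\nu(v)K$ the part of dimension $2$. Lemma 4 gives $N^2|g(v)|+N|\nu(v)|\le C\|v\|_h$. By (4), $P\gamma^2L_0=P$. Since $C^\sigma_\pm(0)=0$, both $P$ and $\gamma^2L_0$ fix $Q$ and $K$ in $X$.

**Lemma 5.** *For $|\mu|>\gamma^{-r}$, the resolvent $(\mu-L_0)^{-1}$ is meromorphic. On $H/\mathbb C$ its poles are among $\gamma^{-2},\gamma^{-4},\dots$, and on $\ker P$ they are among $\gamma^{-4},\gamma^{-6},\dots$. In each case it is bounded, uniformly in $N$, on compact sets avoiding these points.*

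*Proof.* Let $F\subset E_h$ be spanned by the local monomials of dimension less than $r$. We claim that $\operatorname{dist}(D_0^nO,F)\le C\gamma^{-nr}\|O\|_h$. It is enough to treat a monomial of dimension $d$ and radius $\rho$. The operator $D_0^n$ multiplies it by $\gamma^{-nd}$ and divides its radius by $\gamma^n$. There are three cases.

- If $d\ge r$, the factor $\gamma^{-nd}$ suffices.
- If $\rho\ge\gamma^n$, the weight is multiplied by at most $2^r\gamma^{-nr}$.
- Otherwise, apply Taylor's formula at the origin to order $r-d$. The polynomial part lies in $F$. The remainder is an integral of monomials of radius at most $1$, with total mass at most $C\gamma^{-nd}(\gamma^{-n}\rho)^{r-d}$.

By (4) and Lemma 4, the claim also holds for $L_0^n$.

Contractions lower the dimension, so $L_0$ is triangular on $F$, and $\Pi(L_0)F=0$ for $\Pi(\mu)=\prod_{0\le d<r}(\mu-\gamma^{-d})$. Hence $\|\Pi(L_0)L_0^n\|\le C\gamma^{-nr}$, and
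$$\Pi(\mu)(\mu-L_0)^{-1}=\frac{\Pi(\mu)-\Pi(L_0)}{\mu-L_0}+\sum_{n\ge0}\mu^{-n-1}\,\Pi(L_0)L_0^n,$$
where the fraction is a polynomial in $\mu$ and $L_0$. So the resolvent on $E_h$ has at most simple poles at the points $\gamma^{-d}$, with uniform bounds elsewhere.

The residue at $\gamma^{-d}$ takes its values among the eigenvectors. By the claim these lie in $F$, and their top part has dimension $d$. The residue therefore vanishes on $H$ for odd $d$, on $H/\mathbb C$ for $d=0$, and on $\ker P$ for $d=2$. The maximum principle extends the uniform bounds across these removable poles. ∎

For small $v\in X$, put $\nu=\nu(v)$ and $v^\flat=v-\nu K$. One step of the renormalization group is
$$L(v)=D_\nu T_{\sigma_\nu,v^\flat},\qquad\mathcal R(v)=\gamma^2D_\nu\int_0^1T_{\sigma_\nu,sv^\flat}\,v^\flat\,ds\quad\text{modulo constants}.$$
On $X$ we use the coordinates $u=\frac{N-2}{2\pi}g(v)$ and $y=v-g(v)Q\in Y=\mathbb CK\oplus\ker P$.

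**Lemma 6.** *The maps $\mathcal R$ and $L$ satisfy the hypotheses of Lemma 3, uniformly in $N$.*

*Proof.* Lemma 4 gives holomorphy and bounds on a fixed ball. The linear part of $\mathcal R$ is $v\mapsto\gamma^2L_0v^\flat$. Thus $A$ vanishes on $K$ and equals $\gamma^2L_0$ on $\ker P$. Since $r>M+2$, Lemma 5 shows that (2) can fail for $|\zeta|\le M$ only at the points $\pm2k+2\pi ij/\tau$, with $k\ge1$ and $j\in\mathbb Z$. None of these lies in $\mathcal K_M$.

It remains to compute the quadratic term. On constant fields, the quartic part of $\mathbb E_\sigma(Q\,Q_x)$ is $2(N-2)|C^\sigma_+(x)|^2Q$. Indeed, a single contraction in a given flavour leaves a square, which vanishes. So both contractions are in one flavour, which must differ from the two that remain. By the scaling relation and Parseval's formula, the coefficient of $g_0^2$ in $g(\mathcal R(g_0Q))$ is
$$(N-2)\int\frac{\chi(p)^2-\chi(\gamma p)^2}{|p|^2}\,\frac{dp}{4\pi^2}=\frac{N-2}{2\pi}\,\tau.$$
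Hence $u_1(u,0)=u+\tau u^2+O(u^3)$. ∎

We can now identify the limits in Theorem 1. Averaging over rotations and sign changes does not alter expectations, so we may assume that $O,O_2,O_4\in H$. After a change of length unit by a power of $e$, their momenta lie in $|p|\le1$.

Let $\theta$ be smooth and radial, zero near $0$ and equal to $1$ for $|p|\ge1/\gamma$. Then
$$\frac{\chi\theta}{1-\nu\chi\theta}(p)=\sigma_\nu(p)+\frac{(\chi\theta')(\gamma p)}{1-\nu},\qquad\text{where}\quad\theta'(\gamma p)=\frac{(1-\nu)\theta(p)}{1-\nu\theta(p)}.$$
The left-hand side is the symbol obtained by summing the insertions of $\nu K$ on a line of symbol $\chi\theta$. Integrating the field of symbol $\sigma_\nu$ and rescaling the other, we obtain
$$\langle O\rangle_{\chi\theta,v}=\langle L(v)O\rangle_{\chi\theta',\mathcal R(v)}.\tag{5}$$
At each order in $g_0$, this is a rearrangement of finitely many absolutely convergent Feynman integrals.

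Let $v_j=\mathcal R^j(v)$ and $Z_j=\prod_{i<j}(1-\nu(v_i))$. The linear part of $\mathcal R$ is power-bounded. By induction on the order, the Taylor coefficients in $v$ of $v_j$ and $Z_j$ grow at most polynomially in $j$. On $H/\mathbb C$, the spectral radius of $L_0$ is at most $\gamma^{-2}$. Hence, at each order, the field-dependent part of $L(v_{j-1})\cdots L(v_0)O$ is $O(\gamma^{-j})\|O\|_h$, and its constant term converges. The limit $\omega(v)O$ is a formal series in $v$ satisfying
$$\omega(v)\mathbf 1=1,\qquad\omega(v)=\omega(\mathcal Rv)\,L(v).\tag{6}$$

Take $\Lambda=\gamma^n$ and rescale this cutoff to $1$. The data in (1) become $D_0^{-n}O$, $v=g_0Q$ and $\theta=1-\chi(\Lambda\,\cdot/\varepsilon)$. Iterate (5) as long as the condition on $\theta$ allows. After $j$ steps,
$$\theta_j(\gamma^jp)=\frac{Z_j\theta(p)}{1-(1-Z_j)\theta(p)}.$$
During the first $n$ steps the momenta of the observable lie where $\sigma_\nu=0$, so it is only rescaled and becomes $Z_n^{-l/2}O$. At the last step, the coefficients of $\chi\theta_j$ are supported in a fixed annulus, and their derivatives are polynomially bounded in $j$. The field-dependent part of the observable therefore contributes nothing as $\varepsilon\to0$. So (1) exists, and
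$$\langle O\rangle_\Lambda=Z_n^{-l/2}\,\omega(v_n)O,\qquad R_O^\Lambda=\big(\omega(v_n)O\big)\big(\omega(v_n)O_2\big)^{-l/2}.$$

Write the formal curve $g_0\mapsto v_n=(u_n,y_n)$ as a graph $y=Y_n(u)=O(u^2)$. Each coefficient of $Y_{n+1}$ is $A$ applied to the same coefficient of $Y_n$, plus a polynomial in lower-order coefficients. Since $A$ has spectral radius less than $1$, induction on the order gives $Y_n\to\tilde y$. By (6) and uniqueness, the restriction of $\omega$ to this curve is $\tilde\omega$. Thus $R^\Lambda_O$, as a series in $u_n$, converges to
$$s_O(u)=\big(\tilde\omega(u)O\big)\big(\tilde\omega(u)O_2\big)^{-l/2}.$$

By Lemmas 2, 3 and 6, $s_O$ belongs to $\mathcal A_M$ in the variable $w=1/u$. The renormalized variable is given by
$$\frac1z=\frac{N-2}{2\pi}\,s_{O_4}=u+O(u^2).\tag{7}$$
Two applications of Lemma 2(d) give $z=w+c+b(w)$ with $b\in\mathcal A^0_{M-2}$. By inversion and composition, $\tilde S_O$ exists and belongs to $\mathcal A_{M-2}$.

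For every choice of $\tau$, the sequence $\gamma^n$ contains the positive integer powers of $e$. So $\tilde S_O$ does not depend on $M$, $\tau$ or $r$. As $M$ is arbitrary, Lemma 1 yields Theorem 1. ∎

**Remark 1.** The prediction is due to 't Hooft [tH] and Parisi [Pa]; see [Be] for a survey. The model with an infrared regulator was constructed in [GK] and [FMRS], and [FMRS] proves Borel summability in the massive case. For $\varphi^4_4$, the Borel transform is known to converge in a disc [CR], [DFR]. The global picture has been studied in the $1/N$ expansion [MM] and in truncated Schwinger–Dyson equations [BC]. We know of no earlier proof of resurgence for the untruncated correlation functions of an asymptotically free theory. For the free energy at finite density, the Bethe ansatz gives singularities off the lattice $2\mathbb Z$ [MMR]. Theorem 1 shows that this does not happen for vacuum observables.

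**Remark 2.** Gawędzki, Kupiainen and Tirozzi [GKT] proposed viewing renormalons through the invariant curve of a renormalization map. Holomorphic fermionic renormalization maps appear in [GK] and [GMR], and the absorption of $K$ into the covariance follows [BG]. For resurgence of nonlinear difference equations in finite dimension, see [Ec] and [Ka]. Deforming convolution paths by a flow is a technique of Sauzin [Sa], who proved the stability of resurgent series under substitution, composition and inversion. Weights like $W_\lambda$ are used in [CT].

## 2. Infrared and ultraviolet renormalons

We now let $N$ vary. Take $O_2$ in flavour $1$, and
$$O_4=\int f\,\psi^1_+(x_1)\psi^1_-(x_2)\psi^2_+(x_3)\psi^2_-(x_4)\,dx.$$
As usual, we renormalize at non-exceptional momenta: on the support of the Fourier transform of $f$, the total momentum of the first two fields does not vanish. The normalizations of $O_2$ and $O_4$ do not depend on $N$.

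**Theorem 2.** *There are observables $O^+$ of degree $2$ and $O^-$ of degree $4$, and an integer $N_0$, such that for every $N\ge N_0$ the principal branch of $\hat S_{O^\pm}$ is singular at $\zeta=\pm2$. In particular, the coefficients $a_n$ of $g^n$ in either series satisfy*
$$\limsup_{n\to\infty}\Big|\frac{a_n}{n!}\Big|^{1/n}=\frac{N-2}{4\pi},$$
*and the two-point series $\tilde S_{O^+}$ is not Borel summable in the direction $g>0$.*

Put $\delta=1/(N-2)$ and $g_0=2\pi\delta u_0$. In a Feynman graph, the propagators form flavour lines, and each vertex makes two insertions of $B$ on these lines. A closed line gives a factor $N$. It carries an even number of insertions, because $B$ exchanges $\psi_+$ and $\psi_-$.

A graph with $n$ vertices and $2j$ insertions on open lines thus has at most $n-j$ closed lines, and contributes $O(\delta^j)u_0^n$. Equality requires each closed line to carry exactly two insertions, so that the closed lines form chains of bubbles. In particular, the coefficient of $u_0^n$ in $R^\Lambda_O$ is a polynomial in $\delta$ of degree at most $n$.

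**Lemma 7.** *Let $O$ involve only the flavours $1$ and $2$. Suppose that all the coefficients of $R_O^\Lambda$, as a series in $u_0$, are divisible by $\delta^j$. Then, for every $M$, $\delta^{-j}\tilde S_O$ is bounded in $\mathcal A_M$ uniformly in $N$.*

*Proof.* We need a fact about polynomials. Suppose $q$ has degree at most $n$, $q(0)=0$, and $|q(1/m)|\le1$ for all integers $m\ge1$. Then
$$|m\,q(1/m)|\le8n^4\quad\text{for all }m\ge1.\tag{8}$$
Indeed, let $m_0=2n^2$ and $I=[0,1/m_0]$. Markov's inequality gives $\sup_I|q'|\le m_0^2\sup_I|q|$. Every point of $I$ is within $1/(2m_0^2)$ of some $1/m\in I$. Hence $\sup_I|q|\le2$ and $\sup_I|q'|\le8n^4$. This proves (8) for $m\ge m_0$, and it is trivial for $m<m_0$.

Next we check polynomial dependence in the variable $u$. By induction on $k$, each order in $g_0$ of $\mathcal R^k(g_0Q)$ is a finite sum of products of flavour-summed bilinears, with kernels polynomial in $N$. The functionals $g$ and $\nu$ are read off from such an expression by formulas free of $N$. The coefficient of $u_0^n$ in $u_k$ is thus $\delta^{n-1}$ times a polynomial in $N$. It is bounded by Lemma 6, so it is a polynomial in $\delta$ of degree at most $n-1$. Inverting, composing and letting $k\to\infty$, we find that the coefficient of $u^n$ in $s_O$ is a polynomial in $\delta$ of degree at most $n$, divisible by $\delta^j$.

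Let $\mathcal S$ be the simply connected Riemann surface formed by the origin and the homotopy classes of paths which start at $0$ and then avoid $2\mathbb Z$ (see [Sa]). Uniformize it by a map $\varpi$ from a disc or the plane, sending $0$ to the origin. By the Arzelà–Ascoli theorem, all $(M+2)$-arcs lift into some compact set $\varpi(|t|\le\rho)$. Take $\rho'$ slightly larger than $\rho$. Apply Lemma 1 to the images of the radii of $|t|\le\rho'$, and carry out the construction of Section 1 with the constant it provides.

By Lemmas 3 and 6, $\hat s_O\circ\varpi$ is holomorphic on $|t|\le\rho'$ and bounded uniformly in $N$. Its $n$-th Taylor coefficient is a polynomial in $\delta$ of degree at most $n+1$, divisible by $\delta^j$, and bounded by $C\rho'^{-n}$ at all $\delta=1/m$. Applying (8) $j$ times shows that $\delta^{-j}\hat s_O\circ\varpi$ is uniformly bounded on $|t|\le\rho$. Hence $\delta^{-j}s_O$ is bounded in $\mathcal A_{M+2}$.

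The same argument applies to $O_4$ with $j=1$. So the change of variable (7) and its inverse are uniformly bounded, and the lemma follows. ∎

*Proof of Theorem 2.* Let $O$ be as in Lemma 7, and let $\tilde F$ be the coefficientwise limit of $\delta^{-j}\tilde S_O$ as $N\to\infty$. By Vitali's theorem, $\delta^{-j}\hat S_O\to\hat F$ in $|\zeta|<2$.

Suppose that $\hat S_O$ is regular at $2$ for infinitely many $N$. By Theorem 1, it is then holomorphic in $|\zeta-2|<2$ for these $N$. By Lemmas 1 and 7, $\delta^{-j}\hat S_O$ is uniformly bounded on the circle $|\zeta-2|=1$, hence inside it. Montel's theorem makes $\hat F$ regular at $2$. The same reasoning applies at $-2$. It is therefore enough to find $O^\pm$ for which $\hat F$ is singular at $\pm2$.

At each order, the dependence on $\delta$ is polynomial of bounded degree, so we may extract the leading power of $\delta$ before removing the cutoffs. In the graphs below, the infrared cutoff is removed by dominated convergence, since a bubble of momentum $k$ is $O(1+|\log|k||)$.

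Let $J$ be the Fourier transform of $|C_+^\chi|^2$. The function $2\pi J(k)+\log|k|$ is bounded for $|k|\le3$ and has a limit $c_\chi$ at $0$. The chains of bubbles of momentum $k$ sum to
$$\frac{g_0}{1-Ng_0J(k/\Lambda)}=\frac{2\pi\delta}{z_*+\log_\Lambda|k|}+O(\delta^2),$$
where
$$z_*=\fr1{u_0}-\log\Lambda-c_\chi,\qquad\log_\Lambda|k|=\log\Lambda+c_\chi-2\pi J(k/\Lambda).$$
The difference $\log_\Lambda|k|-\log|k|$ is bounded for $|k|\le3\Lambda$ and tends to $0$ pointwise.

At leading order, $O_4$ is given by one chain joining its two open lines. In the limit we therefore have
$$\frac1z=\int\frac{\varrho(k)\,dk}{z_*+\log|k|},$$
where $\varrho$ has integral $1$ and is supported in an annulus. So $z-z_*$ is a convergent series in $1/z_*$. In the Borel plane, such a change of variable is an exponential multiplier composed with the identity plus a Volterra operator with entire kernel [DS, proof of Lemma 2]. It preserves regularity at $\pm2$, and so does its inverse. We may thus compute Borel transforms with respect to $z_*$.

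*The point $2$.* The expectation of an observable quadratic in $\psi^1_+$ has the form $\int m(p)G(p)\,dp$, where $G$ is the ratio of the full propagator to the free one. Choose $O^+$ so that $m$ is smooth, radial and supported in an annulus, with
$$\int m\,dp=0,\qquad\int m\,|p|^{-2}\,dp\ne0.$$
Then Lemma 7 applies with $j=1$. At order $\delta$ one chain is attached at both ends to the open line. Its contribution to $G$ is a non-zero constant times
$$\frac\delta{p_+}\int\frac{\chi\big((p+k)/\Lambda\big)}{(p+k)_-}\,\frac{dk}{z_*+\log_\Lambda|k|}.$$
On $|k|\le\Lambda/2$ the cutoff equals $1$. The mean of $1/(p+k)_-$ over a circle $|k|=s$ is $1/p_-$ for $s<|p|$ and $0$ for $s>|p|$.

The region $|k|>\Lambda/2$ gives a smooth function of $p$ which transforms like $p_+$ under rotations. At each order it equals a multiple of $p_+$ up to an error $O(\Lambda^{-1}\log^C\Lambda)$. This multiple is annihilated by $\int m=0$. Hence, up to a non-zero factor,
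$$\tilde F=\int m(p)\int_0^1\frac{s\,ds}{z_*+\log(s|p|)}\,dp,\qquad\hat F(\zeta)=\frac1{2-\zeta}\int m(p)\,|p|^{-\zeta}\,dp.$$
This has a pole at $2$.

*The point $-2$.* Let $\phi_1,\phi_2\ge0$ be non-zero smooth functions supported in small discs around $(1,0)$ and $(2,0)$. Let $f_i$ have Fourier transform $p_+\phi_i(p)$, and take
$$O^-=\psi^1_+(f_1)\,\psi^1_+(f_2)\,\psi^2_-(\bar f_1)\,\psi^2_-(\bar f_2).$$
By conservation of momentum, graphs in which the two open lines are not connected vanish. Each open line carries an even number of insertions. So Lemma 7 applies with $j=2$, and the leading graphs have two chains joining the two lines. Up to constants, the amplitude of the first line is
$$U(k,k')=\int\phi_1(p)\,\phi_2(k+k'-p)\Big[\frac1{(k-p)_-}+\frac1{(k'-p)_-}\Big]dp,$$
and that of the second is its complex conjugate.

The function $U$ is bounded, and it is supported where $k+k'$ lies in a compact set not containing $0$. As $k\to\infty$,
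$$U(k,k')=-\frac{U_0(k+k')}{k_-^2}+O(|k|^{-3}),\qquad U_0(p')=\int\phi_1(p)\,\phi_2(p'-p)\,(p'-2p)_-\,dp.$$
Here $U_0\not\equiv0$, because $\operatorname{Re}(p'-2p)_->0$ on the support of the integrand. With the cutoff present, the bound $U=O(|k|^{-2})$ holds uniformly in $\Lambda$, since the propagator is odd and its gradient is $O(|k|^{-2})$. Dominated convergence gives, up to a non-zero factor,
$$\tilde F=\iint\frac{|U(k,k')|^2\,dk\,dk'}{(z_*+\log|k|)(z_*+\log|k'|)}.$$
Consequently, for $|\zeta|<2$,
$$\hat F(\zeta)=\zeta\iint|U(k,k')|^2\int_0^1|k|^{-s\zeta}\,|k'|^{-(1-s)\zeta}\,ds\,dk\,dk'.$$
For real $\zeta$ the integrand is non-negative. At $\zeta=-2$ it is asymptotic to $|U_0(k+k')|^2|k|^{-2}$, which is not integrable. By Fatou's lemma, $|\hat F(\zeta)|\to\infty$ as $\zeta\downarrow-2$.

This gives both singularities. Together with Theorem 1, it shows that both Borel transforms have radius of convergence exactly $2$, whence the formula for the growth of $a_n$. ∎

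**Remark 3.** Summing bubble chains is the classical evidence for renormalons [GN], [Be], and the self-energy at order $1/N$ is well known (see [MM]). Such calculations leave open whether the remaining graphs cancel the singularity at a fixed value of $N$. Lemma 7 rules this out for large $N$. Using Markov's inequality to control a $1/N$ expansion is the polynomial method of Chen, Garza-Vargas, Tropp and van Handel [CGTV].

The proof gives no useful value of $N_0$. It also leaves open the nature of the singularities and the growth of $\hat S_O$ at infinity, which would be needed for a Borel–Écalle resummation.
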